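# Max-affine regression, self-selection and polytope learning under log-concave distributions in quasi-polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We learn the maximum of $k$ arbitrary affine functions on $\mathbb R^n$ from noisy examples in time quasi-polynomial in $n$, $k$ and $1/\varepsilon$. The covariates may follow any unknown log-concave distribution, and no separation or conditioning is assumed. Every piece that attains the maximum with probability at least $\varepsilon$ is recovered. In the same time we learn the conditional law of the response in linear regression with self-selection bias. We also learn intersections of $k$ halfspaces under any log-concave distribution, from positive examples alone. In particular, a polytope with polynomially many facets can be learned from uniform samples in quasi-polynomial time.

## 1. Introduction

Let $\ell_j(x)=w_j\cdot x+b_j$, $j\le k$, be unknown affine functions on $\mathbb R^n$. In *max-affine regression* we observe $x$ and $y=\max_j\ell_j(x)+\text{noise}$. In *linear regression with self-selection bias* we observe $x$ and $y=\max_j(\ell_j(x)+\eta_j)$. In both cases the maximizing index is hidden.

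### Previous results

Ghosh, Pananjady, Guntuboyina and Ramchandran [GPGR22] solved max-affine regression with an initialization costing $\exp(\tilde O(k^2))$. Cherapanamjeri, Daskalakis, Ilyas and Zampetakis [CDIZ23] gave the first algorithm for self-selection. Gaitonde and Mossel [GM24] obtained polynomial sample complexity, with time $\mathrm{poly}(n,k,1/\varepsilon)+(\log k/\varepsilon)^{O(k)}$. Kalavasis, Mehrotra and Zhou [KMZ26] reduced the last term to $(k\log k)^{O(k)}$. The best result for both problems is Zhou's [Zho26], with time $(nk/\varepsilon)^{\mathrm{poly}(B/\Delta)}$.

All these end-to-end guarantees require Gaussian covariates. The last four also require $|w_j|\le B$ and an *uncoveredness* condition such as
$$|w_i\cdot w_j|\le |w_i|^2-\Delta^2\qquad(i\ne j).$$
This condition fails whenever one slope lies in the convex hull of the others. When $B/\Delta$ grows like a power of $k$, Zhou's bound is again exponential.

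The Boolean counterpart is learning an intersection of $k$ halfspaces.

- Under log-concave distributions, Vempala [Vem10a] obtained time $(n/\varepsilon)^{O(k)}$ for homogeneous halfspaces. Patel and Vempala [PV26] obtained $\exp(\tilde O(\sqrt n))$ for $k,1/\varepsilon\le\mathrm{poly}(n)$.
- Under the Gaussian, there are also the bounds $n^{\log k\cdot\mathrm{poly}(1/\varepsilon)}$ [KOS08] and $\mathrm{poly}(n)\min\{k^{\log k\cdot\mathrm{poly}(1/\varepsilon)},(k/\varepsilon)^{O(k)}\}$ [Vem10b].
- Learning a polytope from uniform samples goes back to Frieze, Jerrum and Kannan [FJK96]. Efficient algorithms exist for parallelepipeds [FJK96] and simplices [AGR13]. General convex bodies need $2^{\Omega(\sqrt n)}$ samples [GR09].

### New results

Each theorem below asserts the existence of a randomized algorithm. It is given $k$, $\varepsilon$ and independent samples, succeeds with probability at least $0.9$, and uses
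$$\exp\big((\log(nk/\varepsilon))^{C}\big)$$
time and samples, where $C$ is an absolute constant.

**Theorem 1 (max-affine regression).** Let $x$ have an unknown log-concave distribution. Suppose $\mathbb Ey^2\le1$ and $\mathbb E[y\mid x]=f(x):=\max_{j\le k}\ell_j(x)$. One can compute at most $k$ affine functions $\hat\ell_i$ such that:

1. $\mathbb E|f(x)-\max_i\hat\ell_i(x)|\le\varepsilon$;
2. every $\hat\ell_i$ is within $\varepsilon$ of some $\ell_j$;
3. every $\ell_j$ with $\Pr[\ell_j(x)=f(x)]\ge\varepsilon$ is within $\varepsilon$ of some $\hat\ell_i$.

Distances between affine functions are in $L^2$ of the law of $x$. For isotropic $x$ this is the Euclidean distance between coefficient vectors.

**Theorem 2 (self-selection).** Let $x$ have an unknown log-concave distribution. Let $y=\max_{j\le k}(\ell_j(x)+\eta_j)$ satisfy $\mathbb Ey^2\le1$. Here the $\eta_j\sim N(0,\sigma_j^2)$ are independent of each other and of $x$, and the $\sigma_j>0$ are arbitrary and unknown. One can compute a function $h$, evaluable within the same time bound, with
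$$\mathbb E_x\int_{\mathbb R}\big|\Pr[y\le t\mid x]-h(x,t)\big|\,dt\le\varepsilon .$$

**Theorem 3 (polytopes).** Let $D$ be an unknown log-concave measure on $\mathbb R^n$, not necessarily finite. Let $K$ be an intersection of $k$ halfspaces with $0<D(K)<\infty$. From samples of $D$ conditioned on $K$, one can compute a polyhedron $\hat K$ with $D(K\triangle\hat K)\le\varepsilon D(K)$.

Taking $D$ to be Lebesgue measure gives learning from uniform samples. Taking $D$ to be a probability measure gives PAC learning: use the positive examples, or output $\emptyset$ if they are rare.

To my knowledge, no quasi-polynomial algorithm was known for any of these three tasks. For Theorems 1 and 3 this is so even under the Gaussian distribution.

The results have limits. The constant $C$ is large, and the sample complexity is also quasi-polynomial. So [Zho26] remains better for Gaussian covariates with constant $B/\Delta$. Theorem 2 recovers the law rather than the parameters, which cannot be estimated efficiently without further assumptions. Whether polynomial time is possible remains open.

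### The idea

Consider a measure with a sharp edge in an unknown direction $w$. A suitable *convex* polynomial of $w\cdot x$ then has unusually small mean. We relax the search for such $w$ to a semidefinite program. By convexity, any solution defines a convex set of non-negligible measure. Such a set is close to most points of a slightly shrunken Gaussian, and this lets us round the solution. We obtain a short list approximating *all* edge directions (Section 3).

Restricting to a slab around a listed direction magnifies the edge, and we recurse (Section 4). The resulting tree contains accurate facet normals. It also provides weak learners for regression.

Several ingredients come from earlier work. Rounding by reweighting follows [BKS15, BKS17]. The Gaussian comparison in Lemma 4 follows [EL14, BK25]. One-sided weak learning is the theme of reliable learning [KKM12], where polynomials concentrated on a tail were used in [DRZ24]. Recursive partitions into slabs appear in [DIKM26]. Their cost for intersections of halfspaces includes a factor $\exp(m^{O(m)})$ with $m=O(\log(k/\varepsilon))$. The main new ingredient here is Theorem 6.

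## 2. Preliminaries

We count real arithmetic operations. We assume that $n\ge2$, that log-concave measures have densities, and that $\varepsilon$ is below a small absolute constant. The letters $C,c$ denote absolute constants, and $G$ is a standard Gaussian vector.

Given a parameter $p\le1/100$, put
$$\Lambda=\log(n/p),\qquad L=\lceil C_0\Lambda\rceil,$$
where $C_0$ is a sufficiently large absolute constant. We write QP for any bound of the form $\exp(L^{O(1)})$.

Every statistic we estimate is a mean with variance at most QP. So QP fresh samples give error $1/\mathrm{QP}$ with failure probability $1/\mathrm{QP}$. There are QP randomized steps in total, and we assume that all of them succeed.

Call a probability measure *nearly isotropic* if its mean has norm at most $1/20$ and its covariance lies between $I/2$ and $2I$. The empirical mean and covariance of a log-concave distribution give affine coordinates in which it is nearly isotropic. Log-concavity is preserved by products, marginals and conditioning on convex sets.

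We use the following facts about a nearly isotropic log-concave $D$.

- **(L1)** $D(|u\cdot x|>t)\le3e^{-t/2}$ for every unit vector $u$ [LV07].
- **(L2)** One-dimensional marginals have density at most $\sqrt2$, and two-dimensional marginals have density at most $C$ [LV07]. For affine $\ell$, $D(|\ell|\le t)\le Ct/\|\ell\|_{L^2(D)}$ [CW01].
- **(L3)** On $\{|x|\le1/50\}$, the density is at least $e^{-Cn}$ times its supremum [LV07].
- **(L4)** Every log-concave probability measure with covariance $A$ satisfies $\operatorname{Var}\psi\le C\|A\|\log n\cdot\mathbb E|\nabla\psi|^2$ [Kla23]. Hence $D(|\psi-\mathbb E\psi|\ge t)\le C e^{-ct/\sqrt{\log n}}$ for 1-Lipschitz $\psi$ [GrM83].

**Lemma 4.** Let $X$ be nearly isotropic and log-concave, and let $\psi$ be convex and 1-Lipschitz. Then $\mathbb E\psi(\kappa G)\le\mathbb E\psi(X)+1$, where $\kappa=c/\log n$.

*Proof.* Stochastic localization [Eld13, LeV17] gives a martingale $(\nu_s)$ of log-concave probability measures, starting at the law of $X$. Their means $a_s$ and covariances $A_s$ satisfy
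$$da_s=A_s\,dB_s,\qquad dA_s=\sum_iT_i\,dB_s^i-A_s^2\,ds,$$
where $B$ is a Brownian motion and $T_i=\int(x-a_s)_i(x-a_s)(x-a_s)^{\top}d\nu_s$.

Let $\sigma$ be the first time that $\|A_s-A_0\|=1/4$. Until then $I/4\preceq A_s\preceq3I$. For a unit vector $u$ put $T_u=\sum_iu_iT_i$. By symmetry of the third-moment tensor, Cauchy–Schwarz and (L4),
$$u^\top\Big(\sum_iT_i^2\Big)u=\|T_u\|_F^2=\operatorname{Cov}_{\nu_s}\big(u\cdot x,\ (x-a_s)^\top T_u(x-a_s)\big)\le C\sqrt{\log n}\,\|T_u\|_F .$$
Hence $\sum_iT_i^2\preceq C\log n\cdot I$ before time $\sigma$.

Let $M_s$ be the martingale part of $A_s-A_0$. The second derivative of $\operatorname{tr}e^M$ in direction $T$ is at most $\operatorname{tr}(e^MT^2)$. So Itô's formula gives
$$\mathbb E\operatorname{tr}e^{\pm\lambda M_{t\wedge\sigma}}\le ne^{C\lambda^2t\log n}.$$
Take $\lambda=40\log n$ and $t=c/\log^2n$. If $\sigma\le t$, then $\|M_\sigma\|\ge1/4-9t\ge1/8$. Therefore $\Pr[\sigma\le t]\le1/n$.

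The function $U(s,x)=\mathbb E\psi(x+\sqrt{t-s}\,G/4)$ is convex in $x$. Before time $t\wedge\sigma$, the drift of $U(s,a_s)$ is $\frac12\langle A_s^2-I/16,\nabla^2U\rangle\ge0$. Thus
$$\mathbb E\psi(a_0+\sqrt t\,G/4)\le\mathbb E\psi(a_{t\wedge\sigma})+\sqrt{nt}\,\Pr[\sigma\le t]\le\mathbb E\psi(X)+\tfrac12,$$
where the last step uses Jensen's inequality and the martingale property. Finally, $|a_0|\le1/20$. ∎

**Lemma 5.** For even $m\ge2$ there is a nonnegative polynomial $q_m$ of degree $2m^2+2$, with nonnegative coefficients, such that $q_m''$ is a square and
$$s^m\le q_m(s)\le e^{ms}\quad(s\ge0),\qquad q_m(s)\le3^me^{|s|}\quad(s\le1).$$

*Proof.* Let $\rho(s)=\sum_{j=0}^{2m}(2s)^j/(2j)!$. For $s\ge0$ we have $1+s\le\rho(s)\le e^s$. For $s<0$ the full series equals $\cos\sqrt{2|s|}$. Since $(2j)!\ge j!\,j^j$, the omitted terms total at most $e^{|s|/m}-1$ in absolute value. So $|\rho(s)|\le e^{|s|/m}$ for $s<0$.

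Define $q_m$ by $q_m''=m^2\rho^m$ and $q_m(0)=q_m'(0)=0$. Integrating twice gives the bounds. ∎

From now on fix
$$m=4L^{23},\qquad d=2m^2+2,\qquad q_w(x)=q_m(w\cdot x/L^2).$$
For a unit vector $w$ and a nearly isotropic log-concave $D$, Lemma 5 and (L1) give
$$\|q_w\mathbf 1_{\{w\cdot x\le L^2\}}\|_{L^2(D)}\le2\cdot3^m,\qquad\|q_w\|_{L^2(D)}\le\exp(L^{47}).\tag{1}$$
As a polynomial in $x$, $q_w$ has coefficients of total absolute value at most QP.

A *weighted measure* is $\mu=\theta D$, where $D$ is a log-concave probability measure and $0\le\theta\le1$. We access it through samples $(x,\Theta)$ with $x\sim D$, $\Theta\in[0,1]$ and $\mathbb E[\Theta\mid x]=\theta(x)$.

## 3. Listing all edge directions

**Theorem 6.** Let $D$ be nearly isotropic and log-concave, and let $\mu=\theta D$ have mass at least $p$. In QP time one can compute a list of at most $2^{m+1}$ unit vectors such that every unit $w$ with $\int q_w\,d\mu\le6^m$ is within $3/L$ of the list.

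A *pseudo-expectation* is a linear functional $\tilde{\mathbb E}$ on polynomials in $w$ of degree at most $d$ that satisfies
$$\tilde{\mathbb E}1=1,\qquad\tilde{\mathbb E}P^2\ge0,\qquad\tilde{\mathbb E}[(|w|^2-1)P]=0$$
whenever the degrees permit. It obeys Cauchy–Schwarz, and it has absolute value at most 1 on monomials.

For fixed $x$, the functional $P\mapsto\tilde{\mathbb E}P(w\cdot x)$ on univariate polynomials is integration against a probability measure on $[-|x|,|x|]$. This follows from the Markov–Lukács theorem, because $|x|^2|w|^2-(w\cdot x)^2$ is a sum of squares.

For even $j\le m$ define
$$M_j(x)=\tilde{\mathbb E}(w\cdot x)^j,\qquad N_j=M_j^{1/j}.$$
Each $M_j$ is convex and homogeneous, so $N_j$ is a seminorm. Moreover $N_2\le N_4\le\dots\le N_m\le|\cdot|$.

Call $\tilde{\mathbb E}$ *admissible* if $\tilde{\mathbb E}\int q_w\,d\mu\le7^m$.

**Lemma 7.** If $\tilde{\mathbb E}$ is admissible, then $\mathbb EN_m(G)\le L^3$.

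*Proof.* The function $Q(x)=\tilde{\mathbb E}q_w(x)$ is nonnegative. It is convex because $q_m''$ is a square. Consider the convex set $S=\{Q\le8^m\}$. Markov's inequality gives $\mu(S^c)\le(7/8)^m\le p/2$, so $D(S)\ge p/2$.

Let $\psi=\operatorname{dist}(\cdot,S)$. By (L4), $\int\psi\,dD\le C\Lambda^{3/2}$. By Lemma 4 and Markov's inequality, with probability at least $1/2$ both $\kappa G$ and $-\kappa G$ lie within $L^2$ of $S$.

If $x=x'+e$ with $x'\in S$ and $|e|\le L^2$, then $Q(x/2)\le(Q(x')+Q(e))/2\le8^m$. Also $q_m(s)+q_m(-s)\ge s^m$ for all real $s$. So with probability at least $1/2$,
$$\Big(\frac{\kappa}{2L^2}\Big)^mM_m(G)\le Q(\kappa G/2)+Q(-\kappa G/2)\le2\cdot8^m.$$
The median of $N_m(G)$ is therefore at most $32L^2/\kappa\le L^3/2$. Since $N_m$ is 1-Lipschitz, its Gaussian mean and median differ by at most 1. ∎

**Lemma 8.** Let $l=m/2$. Given an admissible $\tilde{\mathbb E}$, one can find in QP time vectors $x,g$ such that $|g|\ge cL^{-6}$, $|g\cdot y|\le N_m(y)$ for all $y$, and the matrix
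$$\Gamma=\tilde{\mathbb E}[(w\cdot x)^{l-2}ww^\top]\,/\,M_{l-2}(x)$$
satisfies $v^\top\Gamma v\ge1-L^{-4}$ for $v=g/|g|$. The matrix $\Gamma$ is positive semidefinite with trace 1.

*Proof.* Write $N=N_l$. Its distributional Laplacian is a nonnegative measure. Gaussian integration by parts and homogeneity give
$$\mathbb E\,\Delta N(G)\le\mathbb E[G\cdot\nabla N(G)]=\mathbb EN(G)\le L^3.$$
The variable $M_2(G)$ has mean 1 and second moment at most 3. By Paley–Zygmund, $N_2(G)\ge1/2$ with probability at least $3/16$. So with probability at least $3/16-1/10$, the point $x=G$ satisfies
$$N_2(x)\ge\tfrac12,\qquad N_m(x)\le20L^3,\qquad\Delta N(x)\le20L^3.$$
These conditions can be checked, so repeated sampling finds such a point. All quantities below are evaluated at it.

Put
$$g=\nabla N=N^{1-l}\,\tilde{\mathbb E}[(w\cdot x)^{l-1}w],\qquad\beta=M_{l-2}/N^{l-2}.$$
As the gradient of a seminorm, $g$ satisfies $|g\cdot y|\le N(y)\le N_m(y)$ for all $y$. Differentiating again and using $|w|^2=1$ gives $\Delta N=(l-1)(\beta-|g|^2)/N$. Hence
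$$\beta-|g|^2\le400L^6/(l-1).$$

Even moments are log-convex, so $M_l/M_{l-2}\le(M_{2l}/M_l)^{2/l}=N_m^4/N^2$. It follows that $\beta\ge(N/N_m)^4\ge(40L^3)^{-4}$. Since $l=2L^{23}$, we obtain $|g|^2/\beta\ge1-L^{-4}$ and $|g|\ge cL^{-6}$.

Finally, by Cauchy–Schwarz,
$$N^{2l-2}|g|^2=\big(\tilde{\mathbb E}[(w\cdot x)^{l-1}(w\cdot v)]\big)^2\le M_l\,M_{l-2}\,v^\top\Gamma v.$$
This says $v^\top\Gamma v\ge|g|^2/\beta$. ∎

*Proof of Theorem 6.* Estimate the polynomial $w\mapsto\int q_w\,d\mu$ by a polynomial $\hat P$, with total coefficient error at most 1. Start with an empty list. Repeatedly search for a pseudo-expectation satisfying $\tilde{\mathbb E}\hat P\le6^m+2$ and
$$\tilde{\mathbb E}\big[(1-L^{-2}-(w\cdot v')^2)P^2\big]\ge0\quad\text{for all listed }v'\text{ and all }P\text{ with }\deg P\le m.\tag{2}$$
This is a semidefinite program, and every solution is admissible. If a solution is found, apply Lemma 8 and add $v$ to the list. Otherwise stop and output the listed vectors with both signs.

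*Coverage.* Suppose that a unit $w$ has $\int q_w\,d\mu\le6^m$ and $\sin\angle(w,v')\ge2/L$ for every listed $v'$. Then the uniform measure on a spherical cap of radius $1/\mathrm{QP}$ about $w$ is strictly feasible, with margin $1/\mathrm{QP}$, when polynomials are taken modulo $|w|^2-1$. So the ellipsoid method finds a solution. Thus when the procedure stops, every such $w$ is within $3/L$ of the output.

*Termination.* Let $v$ be a new vector and $v'$ an earlier one. Taking $P=(w\cdot x)^{(l-2)/2}$ in (2) gives $v'^\top\Gamma v'\le1-L^{-2}$. Therefore
$$\sin\angle(v,v')=\|vv^\top-v'v'^\top\|\ge v^\top\Gamma v-v'^\top\Gamma v'\ge L^{-2}/2.$$
So the vectors $g_1,g_2,\dots$ from successive rounds are pairwise at distance at least $cL^{-8}$.

Suppose there are $2^m$ rounds. The average of their pseudo-expectations is admissible; let $\bar N_m$ be its seminorm. The seminorm $N_m$ of each round is at most $2\bar N_m$, so $|g_i\cdot y|\le2\bar N_m(y)$ for all $i$ and $y$. Sudakov's minoration and Lemma 7 give
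$$cL^{-8}\sqrt m\le\mathbb E\max_i g_i\cdot G\le2L^3.$$
This is false for $m=4L^{23}$. So there are fewer than $2^m$ rounds. ∎

## 4. The localization tree

Let $\mu=\theta D$ be a weighted measure and put $\tau=1/100$. We build a tree of convex regions with root $\mathbb R^n$ and depth $\lceil\log_2(1/p)\rceil+1$.

For a node $R$, let $D_R$ be $D$ conditioned on $R$, and let $\mu_R=\theta D_R$. Using rejection sampling, compute a *chart*: affine coordinates in which $D_R$ is nearly isotropic. Run Theorem 6 on $\mu_R$ in this chart. We enforce its time and list-size bounds even if $\mu_R$ has mass below $p$.

For each listed $v$ and each $t\in\tau\mathbb Z\cap[-L,L]$, form the children
$$R^0=R\cap\{|v\cdot x-t|\le3\tau\},\qquad R^+=R\cap\{v\cdot x>t+3\tau\}.$$
By estimating masses, we keep every child of $D$-mass at least $p^{10}$ and no child of mass below $p^{10}/2$. The tree has QP nodes and is built in QP time.

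A *feature* is $\mathbf 1_R$ times a monomial of degree at most $L^{C_1}$ in the chart of a node $R$. Here $C_1$ is a large absolute constant. There are QP features. Each has $L^4(D)$ norm at most QP, by (L1) and Hölder's inequality.

Call a node $R$ at depth $i$ *good* if $D(R)\le6^{-i}$ and $\mu(R)\ge3^{-i}p$. Then $\mu_R$ has mass at least $2^ip$. Consequently
$$i\le\log_2(1/p),\qquad D(R)\ge3^{-i}p\ge p^3.$$

**Lemma 9.** Let $R$ be good. In its chart, let $|w|=1$ and $|b|\le L$. Then one of the following holds.

- **(Tail)** $\int q_w\,d\mu_R>6^m$.
- **(Edge)** Some pair $R^0,R^+$ as above has $D(R^0)\le D(R)/6$ and satisfies the following outside a set of $D$-mass $p^{20}$:
$$w\cdot x>b+\tau\ \text{ on }R^+,\qquad w\cdot x<b-\tau\ \text{ on }R\setminus(R^0\cup R^+).$$

*Proof.* If (Tail) fails, some listed $v$ has $|v-w|\le3/L$. Choose $t$ with $|t-b|\le\tau$. By (L1), $|(v-w)\cdot x|\le\tau$ outside a set of $D_R$-mass $p^{20}$. This gives the two inequalities. By (L2), $D_R(R^0)\le6\sqrt2\,\tau<1/6$. ∎

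**Proposition 10 (weak learning).** Let $H$ be a halfspace with $\mu(H)\ge p$. Let $r$ satisfy $\|r\|_{L^2(D)}\le1$, and suppose $r\ge p$ holds $\mu$-almost everywhere on $H$. Then some feature $\phi$ has $|\int\phi r\,d\mu|\ge1/\mathrm{QP}$.

*Proof.* Call a node $R'$ *pure* if $\mu(R'\cap H)\ge p^4$ and $D(R'\setminus H)\le p^{20}$. For a pure node, Cauchy–Schwarz gives $\int_{R'}r\,d\mu\ge p^5-p^{10}$. So the feature $\mathbf 1_{R'}$ works.

Take a node $R$ of maximal depth $i$ subject to $D(R)\le6^{-i}$ and $\mu(R\cap H)\ge3^{-i}p$. The root qualifies, and $R$ is good. In its chart write $H=\{w\cdot x\ge b\}$ with $|w|=1$. Since $D_R(H)\ge p$, (L1) gives $b\le L$. If $b<-L$, then $R$ is pure. Otherwise apply Lemma 9.

In case (Tail), use (1) and $\|r\|_{L^2(D_R)}\le p^{-3/2}$ to get
$$\int q_wr\,d\mu_R\ge p(6^m-2\cdot3^m)-2\cdot3^mp^{-3/2}\ge1.$$
Expanding $q_w$ in monomials gives the required feature.

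In case (Edge), maximality gives $\mu(R^0\cap H)<3^{-i-1}p$. Hence $\mu(R^+\cap H)\ge\frac23p^3-p^{20}\ge p^4$. So $R^+$ is a node, and it is pure. ∎

**Proposition 11 (finding facets).** Let $D$ be nearly isotropic and put $\zeta=\exp(-L^{48})$. In QP time one can compute a list of unit vectors with the following property. Suppose $|a|=1$, $\mu(a\cdot x>b)\le\zeta$, and the slab $S=\{b-\omega\le a\cdot x\le b\}$ has $\mu(S)\ge2p$. Then $a$ is within $L\omega^2/p$ of the list.

*Proof.* The chart of a node $R$ determines the covariance of $D_R$ up to a factor 2. For each node, list both signs of a unit vector $\hat a_R$, in the original coordinates, that minimizes the estimated variance.

Take a node $R$ of maximal depth $i$ subject to $D(R)\le6^{-i}$ and $\mu(S\setminus R)\le ip^{20}$. Then $\mu(S\cap R)\ge p$, so $R$ is good. In its chart write $\{a\cdot x\le b\}$ as $\{w\cdot x\le b'\}$ with $|w|=1$.

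Suppose $S$ has width at most $\tau$ in this chart. Then $|b'|\le L$ by (L1). By (1),
$$\int q_w\,d\mu_R\le2\cdot3^m+\exp(L^{47})\sqrt{\zeta/p^3}\le6^m.$$
So (Edge) holds, and $R^0$ contains all but $p^{20}$ of the mass of $S\cap R$. This contradicts maximality.

Thus the width exceeds $\tau$, which means that $a\cdot x$ has standard deviation $O(\omega)$ under $D_R$. The same then holds for $\hat a_R\cdot x$. By (L1), some slab $S'$ with normal $\hat a_R$ and width $O(\Lambda\omega)$ has $D_R(S')\ge1-p/2$. By (L2),
$$p/2\le D(S\cap S')\le\frac{C\Lambda\omega^2}{\sin\angle(a,\hat a_R)}.$$
This proves the claim. ∎

## 5. Max-affine regression

We use standard boosting for the squared loss.

**Lemma 12.** Let $\mathbb Ey^2\le1$ and $F(x)=\mathbb E[y\mid x]$. Suppose that, given any $h$ with $\|F-h\|_2\le1$, we can compute in QP time a family of *tests* $g$ such that:

- each test has $\|g\|_4\le\mathrm{QP}$ and can be evaluated from $x$ and $h(x)$ in QP time;
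- unless $h$ has a certain property, some test has $|\mathbb E[g(F-h)]|\ge1/\mathrm{QP}$.

Then we can find an $h$ with that property in QP time. If $0\le F\le1$, it suffices to consider $0\le h\le1$.

*Proof.* Clipping $g$ to $[-M,M]$ changes its correlation with $F-h$ by at most $\|g\|_4^2/M$. After clipping and rescaling, we may assume that $|g|\le1$ and that the guaranteed correlation is $\delta=1/\mathrm{QP}$.

Start with $h=0$ and estimate every $\mathbb E[g(y-h)]$ to within $\delta/4$. If no estimate has absolute value at least $3\delta/4$, then $h$ has the property. Otherwise replace $h$ by $h\pm\delta g/2$ for the corresponding test and sign. This lowers $\|F-h\|_2^2$ by at least $\delta^2/4$, so there are at most $4/\delta^2$ updates.

The hypothesis is evaluated by replaying the updates in order. If $0\le F\le1$, clipping $h$ to $[0,1]$ only lowers the error. ∎

**Proposition 13.** Let $x\sim D$ be log-concave, $\mathbb Ey^2\le1$, and $F=\mathbb E[y\mid x]\ge f=\max_{j\le k}\ell_j$. In time $\exp((\log(nk/\eta))^{O(1)})$ one can compute $h$ with
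$$\mathbb E|h-f|\le\mathbb E(F-f)+7\eta.$$

By Jensen's inequality, the hypothesis $F\ge f$ also holds in the model of [GM24] with arbitrarily dependent centered noise. There $\mathbb E(F-f)$ is the mean selection bias.

*Proof.* We may assume $\eta$ is small. We apply Lemma 12 to the property
$$|\mathbb E(F-h)|\le\eta\quad\text{and}\quad\mathbb E(f-h)_+\le3\eta.$$
It suffices because $\mathbb E|h-f|=\mathbb E(h-f)+2\mathbb E(f-h)_+$. The constant test detects failure of the first condition.

Suppose the second condition fails, and put $r=F-h$. Since $f-h\le r$ and $\|r\|_2\le1$, Cauchy–Schwarz gives $\Pr[f>h+2\eta]>\eta^2$. Let $B=1+4\sqrt k/\eta$. Since $\|h\|_2\le2$, some $j$ satisfies
$$\Pr[\ell_j>h+2\eta,\ |h|\le B-1]\ge\eta^2/(2k).$$

Add an independent coordinate $t$, uniform on $[-B,B]$. The law of $(x,t)$ is log-concave. Give it the weight
$$\theta(x,t)=\mathbf 1\{\eta\le t-h(x)\le2\eta\},$$
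which does not depend on $j$. The halfspace $H=\{t\le\ell_j(x)\}$ has $\mu(H)\ge p:=\eta^3/(4kB)$. On $H\cap\{\theta=1\}$ we have $r\ge\ell_j-h\ge\eta\ge p$.

By Proposition 10, one of the functions $g(x)=\mathbb E_t[\theta(x,t)\phi(x,t)]$, with $\phi$ a feature, has $|\mathbb E[gr]|\ge1/\mathrm{QP}$. Each $g(x)$ is the integral of a polynomial over an interval determined by $x$ and $h(x)$. So these functions are valid tests. ∎

*Proof of Theorem 1.* Put $D$ in nearly isotropic position. The $L^2(D)$ norm of an affine function is then comparable to the norm of its coefficient vector, and we measure distances by the latter. Set
$$\pi=(\varepsilon/k)^5,\qquad B=\pi^{-2},\qquad\omega=(\pi/n)^{20},\qquad p=\pi\omega/(16B).$$
Let $L$ and $\zeta$ correspond to this $p$ in dimension $n+1$.

Write $\pi_j=\Pr[\ell_j=f]$, and call $j$ *heavy* if $\pi_j\ge\pi$. Since $\mathbb Ef^2\le1$, we have $|\ell_j(x)|\le\sqrt{2/\pi_j}$ with probability at least $\pi_j/2$. By (L2),
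$$\|\ell_j\|_2\le C\pi_j^{-3/2}.\tag{3}$$
So heavy pieces have coefficient norm at most $B$.

*Denoising.* Apply Proposition 13 with $7\eta=\omega\zeta$. This gives $h$ with $|h-f|\le\omega$ outside a set of probability $\zeta$. The time is still QP, because $\log(1/\zeta)=L^{48}$.

*Candidates.* Add a coordinate $t$, uniform on $[-2,2]$, and use the weight $\theta=\mathbf 1\{Bt\ge h(x)+\omega\}$. For heavy $j$,
$$\mu(Bt<\ell_j(x))\le\zeta,\qquad\mu\big(\ell_j(x)\le Bt\le\ell_j(x)+3\omega\big)\ge\frac\pi2\cdot\frac\omega{4B}=2p.$$
For the second bound, restrict to points $x$ with $f=\ell_j$, $|f|\le B$ and $|h-f|\le\omega$, and to $Bt-\ell_j(x)\in[2\omega,3\omega]$.

This slab has width at most $3\omega/B$. Its unit normal is proportional to $(w_j,-B)$, so its last coordinate has absolute value at least $1/\sqrt2$. Proposition 11 therefore gives a list of slopes containing one within $O(L\omega/\pi)$ of $w_j$. Combine each slope with every intercept in $\omega\mathbb Z\cap[-B,B]$. Every heavy piece is now within $\omega^{3/4}$ of a candidate.

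*Pruning.* For each candidate $\ell$, estimate $\Pr[|\ell-h|\le\sqrt\omega]$. Keep all candidates for which it is at least $3\pi/4$, and none for which it is below $\pi/2$. By Chebyshev's inequality, the candidates within $\omega^{3/4}$ of heavy pieces are kept.

If $\ell$ is kept, then $\Pr[|\ell-\ell_i|\le2\sqrt\omega]\ge\pi/(4k)$ for some $i$. By (L2), $\ell$ is within $Ck\sqrt\omega/\pi\le\omega^{1/4}$ of $\ell_i$.

Output a maximal set of kept candidates with pairwise distances greater than $2\omega^{1/4}$. It has at most $k$ members, and every heavy piece is within $3\omega^{1/4}$ of one of them. This proves conclusions 2 and 3.

*Prediction.* Let $\hat f$ be the maximum of the outputs and $f_0$ the maximum of the heavy pieces. Then $f_0-e\le\hat f\le f+e$ for a nonnegative function $e$ with $\|e\|_2\le Ck\omega^{1/4}$.

The difference $f-f_0$ vanishes outside a set of probability $k\pi$. It is at most $f-\ell_j$ for a piece with $\pi_j\ge1/k$, so its $L^2$ norm is $O(k^{3/2})$ by (3). Hence
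$$\mathbb E|f-\hat f|\le Ck\omega^{1/4}+Ck^2\sqrt\pi\le\varepsilon.\qquad∎$$

## 6. Polytopes

*Proof of Theorem 3.* Let $\nu$ be $D$ conditioned on $K$, and put $\nu$ in nearly isotropic position. Write $K=\bigcap_j\{a_j\cdot x\le b_j\}$ with $|a_j|=1$. By (L3), $b_j\ge1/50$. Set
$$\alpha=(\varepsilon/nk)^2,\qquad\omega=\alpha^{10},\qquad\sigma=\omega^{1/3},\qquad p=\alpha\omega/2.$$

*Algorithm.* Apply Proposition 11 to $\nu$ with $\theta=1$, and let $N$ be the size of the list. Draw $N'=\lceil400N/\varepsilon\rceil$ new samples. For each listed $\hat a$, let $b(\hat a)$ be the largest value of $\hat a\cdot x$ among these samples. Output
$$\hat K=(1-\sigma)P,\qquad\text{where }P=\bigcap_{\hat a}\{\hat a\cdot x\le b(\hat a)\}.$$

*Little of $K$ is lost.* By exchangeability, $\mathbb E\,\nu(P^c)\le N/N'$. So $\nu(P)\ge1-\varepsilon/4$ with probability at least $0.99$. By log-concavity and (L3), the density $\rho$ of $\nu$ satisfies $\rho((1-\sigma)x)\ge e^{-Cn\sigma}\rho(x)$. Hence
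$$\nu(\hat K)\ge(1-\sigma)^ne^{-Cn\sigma}\nu(P)\ge1-\varepsilon/2.\tag{4}$$

*The output nearly avoids the boundary of $K$.* Let $S_j=\{b_j-\omega\le a_j\cdot x\le b_j\}$. We claim that
$$\nu(\hat K\cap S_j)\le\alpha\omega\quad\text{for all }j.\tag{5}$$
This is immediate if $\nu(S_j)<\alpha\omega$. Otherwise some listed $\hat a$ has $|\hat a-a_j|\le2L\omega^{0.9}$. By (L1), $|(\hat a-a_j)\cdot x|\le\sqrt\omega$ outside a set of $\nu$-mass $\exp(-\omega^{-1/3})$. This mass is smaller than both $\alpha\omega$ and $1/(100kN')$.

So with probability at least $0.99$, $b(\hat a)\le b_j+\sqrt\omega$ for all such $j$. Every $x\in\hat K$ outside the exceptional set then satisfies
$$a_j\cdot x\le(1-\sigma)(b_j+\sqrt\omega)+\sqrt\omega<b_j-\omega.$$
This proves (5).

*Little is added outside $K$.* Let $K_s=\bigcap_j\{a_j\cdot x\le b_j+s\}$ and $V(s)=D(\hat K\cap K_s)/D(K)$. By (4) and (5), $V(0)\ge1/2$ and $V(0)-V(-\omega)\le k\alpha\omega$. The Prékopa–Leindler inequality shows that $V$ is log-concave. It is therefore finite and continuous on $[0,\infty)$, and
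$$V(s)\le V(0)e^{4k\alpha s}\qquad(s\ge0).\tag{6}$$

Suppose $V(s^*)=(1+\varepsilon/2)V(0)$ for some $s^*$. Let $\nu^*$ be $D$ conditioned on $\hat K\cap K_{s^*}$. This log-concave measure is within $O(\varepsilon)$ of $\nu$ in total variation. So it gives mass at least $3/4$ to the ball of radius $10\sqrt n$ about the origin.

Borell's lemma [Bor74] says that the mass outside the $t$-fold dilate of such a ball is at most $Ce^{-ct}$. Thus $\nu^*(|x|>s)\le\varepsilon/8$ for $s=C\sqrt n\log(1/\varepsilon)$. Since $K_s$ contains the ball of radius $s$,
$$V(s)\ge(1-\varepsilon/8)V(s^*)\ge(1+\varepsilon/4)V(0).$$
This contradicts (6) by the choice of $\alpha$.

Letting $s\to\infty$, we conclude that $D(\hat K\setminus K)\le(\varepsilon/2)D(K)$. Together with (4), this proves the theorem. ∎

## 7. Self-selection

Noise inside the maximum softens the edges. We localize until an edge no longer looks sharp, and then use moments.

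**Lemma 14.** Let $S$ be a sufficiently large even integer and $M=S^{12}$. Let $\nu_1,\nu_2$ be nonnegative measures on $\mathbb R$ with
$$\int e^{|s|/S}d\nu_i\le2\quad(i=1,2),\qquad\int_0^\infty e^{s^2/2}d\nu_1\le1.$$
Suppose their moments of degrees $0,\dots,2M^2+2$ agree to within $e^{-M}$. Then $|\int e^{\mathrm i\xi s}d(\nu_1-\nu_2)|\le e^{-S}$ for all real $|\xi|\le S$.

*Proof.* Lemma 5 and $\sqrt Ms\le(M+s^2)/2$ give $\int q_M(s/\sqrt M)\,d\nu_1\le3\cdot3^M$. The coefficients of this polynomial sum to at most $e^{\sqrt M}$. So its integral against $\nu_2$ is at most $4\cdot3^M$. With $b=9\sqrt M$, it follows that $\nu_i(s>b)\le4e^{-M}$ for both measures.

Define
$$J(z)=\int_{s\le b}e^{z(s-b)}\,d(\nu_1-\nu_2).$$
On $\operatorname{Re}z>-1/S$ this function is analytic and bounded by $e^b$.

For $|z|\le1/(4S)$, expand $\int e^{zs}d(\nu_1-\nu_2)$ in moments. The terms of degree at most $M$ total at most $2e^{-M}$. The term of degree $j>M$ is at most $4\cdot4^{-j}$. By Cauchy–Schwarz, the range $s>b$ contributes at most $6e^{-M/2}$ to the integral. Hence $|J(z)|\le e^{b-M/2}$ on this disc.

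The map $u=z/(z+2/S)$ sends the half-plane onto the unit disc, and $|u|\le1/9$ implies $|z|\le1/(4S)$. At $z=\mathrm i\xi$ with $|\xi|\le S$, we have $\log(1/|u|)\ge S^{-4}$. Hadamard's three-circles theorem gives
$$|J(\mathrm i\xi)|\le\exp\big(b-M/(6S^4)\big)=\exp(9S^6-S^8/6).$$
Restoring the range $s>b$ costs at most $8e^{-M}$. ∎

*Proof of Theorem 2.* Add an independent coordinate $t$, uniform on $[-4/\varepsilon,4/\varepsilon]$. Let $D$ be the law of $u=(x,t)$. With $\Phi$ the standard normal distribution function, the label $\mathbf 1\{y\le t\}$ has conditional mean
$$F(u)=\prod_j\Phi(-s_j(u)),\qquad s_j(u)=(\ell_j(x)-t)/\sigma_j.$$

It suffices to find $h$ with $\|F-h\|_2\le\eta:=\varepsilon^2/16$. Indeed, extend $h$ by 0 for $t<-4/\varepsilon$ and by 1 for $t>4/\varepsilon$. The error in the theorem is then at most $8\eta/\varepsilon+\mathbb E(|y|-4/\varepsilon)_+\le\varepsilon$.

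We apply Lemma 12. Let $0\le h\le1$, put $r=F-h$, and suppose $\|r\|_2>\eta$. Set $p=(\eta/k)^4$ and build the tree for $\theta=(F+h)/2$. The labels give the required access to this weight. Our tests are the features and $\log\tilde h$, where $\tilde h=\max(h,p)$.

*Step 1: reduction to one regressor.* Put
$$\gamma(s)=p+(1-p)\Phi(-s),\qquad\Psi(s)=\frac{\log\gamma(s)}{\log p}\in[0,1],\qquad\tilde F=\prod_j\gamma(s_j).$$
Then $|r-(\tilde F-\tilde h)|\le kp$ and $|\log\tilde F-\log\tilde h|\le k\log(1/p)$. Since $(a-b)(\log a-\log b)\ge(a-b)^2$ for $a,b\in(0,1]$,
$$\mathbb E[r(\log\tilde F-\log\tilde h)]\ge(\eta-kp)^2-k^2p\log(1/p)\ge\eta^2/2.$$
So either $|\mathbb E[r\log\tilde h]|\ge\eta^2/4$ and we are done, or some $s=s_j$ satisfies $|\mathbb E[r\Psi(s)]|\ge2p$. Fix such an $s$.

We need two properties of $\Psi$. First, $0\le\Psi'\le\Phi'/p$. So $\Psi$ is within $p^{20}$ of 0 on $(-\infty,-L]$ and within $p^{20}$ of 1 on $[L,\infty)$.

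Second, $\Phi'\le C\sqrt\Lambda\,\gamma$ on $\mathbb R$, by the Mills ratio bound where $\Phi'>p$ and trivially elsewhere. Moving the argument off the real axis by at most $1/L$ therefore changes $\gamma$ by at most half its value. In that strip $\Psi'$ is analytic and $|\Psi'(z)|\le4\Phi'(\operatorname{Re}z)/p$. Shifting the contour bounds its Fourier transform:
$$|\widehat{\Psi'}(\xi)|\le(4/p)e^{-|\xi|/L}.\tag{7}$$

*Step 2: localization.* Take a node $R$ of maximal depth $i$ subject to
$$D(R)\le6^{-i},\qquad\Big|\int_Rr\,\Psi(s)\,dD\Big|\ge2\cdot3^{-i}p.$$
It is good because $|r|\le2\theta$.

Call a node $R'$ *settled* if $|\int_{R'}r\Psi(s)\,dD|\ge p^4$ and, outside a set of mass $p^{20}$, either $s\ge L$ throughout $R'$ or $s\le-L$ throughout $R'$. Then $\Psi(s)$ is nearly constant on $R'$, so $|\int_{R'}r\,dD|\ge p^5$. Hence a settled node supplies a successful test.

In the chart of $R$ write $s=\lambda\,w\cdot u+s_0$, with $|w|=1$ and $\lambda>0$. If $|s_0|>\lambda L/2+L$, then $R$ is settled by (L1). So assume $|s_0|\le\lambda L/2+L$.

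*Step 3: the case $\lambda\ge L^{24}$.* Apply Lemma 9 with $b=-s_0/\lambda$, which has $|b|\le L$. Where $w\cdot u>L^2$ we have $F\le\Phi(-s)\le e^{-\lambda^2/2}$. So (1) gives $\int q_wF\,dD_R\le3\cdot3^m$.

In case (Tail), the identity $r=2F-2\theta$ gives $\int q_wr\,dD_R\le-1$. Expanding $q_w$ in monomials gives a successful feature.

In case (Edge), maximality gives $|\int_{R^0}r\Psi(s)\,dD|<2\cdot3^{-i-1}p$. The set $R\setminus(R^0\cup R^+)$ contributes at most $2p^{20}$ to the integral, since $\lambda\tau\ge L$. Hence $|\int_{R^+}r\Psi(s)\,dD|\ge p^4$. So $R^+$ is a node, and it is settled.

*Step 4: the case $\lambda<L^{24}$.* Let $\nu_1$ and $\nu_2$ be the images of $FD_R$ and $hD_R$ under $s$. They satisfy the integrability hypotheses of Lemma 14 with $S=2L^{26}$, by (L1) and $F\le\Phi(-s)$.

Suppose they also satisfy its moment hypothesis. Put $\chi(\xi)=\int e^{\mathrm i\xi s}d(\nu_1-\nu_2)$. Fourier inversion for $\Psi(s)-\Psi(0)$ and (7) give
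$$\Big|\int\Psi\,d(\nu_1-\nu_2)\Big|\le|\chi(0)|+\frac4p\int e^{-|\xi|/L}\,\frac{|\chi(\xi)-\chi(0)|}{|\xi|}\,d\xi.$$
The quotient is always at most $\int|s|\,d(\nu_1+\nu_2)\le4S$. For $|\xi|\le S$, Lemma 14 also bounds it by $2e^{-S}/|\xi|$, and hence by $\sqrt{8Se^{-S}/|\xi|}$. So the right side is at most
$$(CSL/p)\big(e^{-S/2}+e^{-S/L}\big)<p.$$
But the left side equals $|\int r\Psi(s)\,dD_R|\ge2p$, a contradiction.

Therefore $|\int s^jr\,dD_R|>e^{-M}$ for some $j\le2M^2+2$, where $M=S^{12}=L^{O(1)}$. Take $C_1$ large enough that $L^{C_1}\ge2M^2+2$. Expanding $s^j$ in monomials gives a feature with correlation at least $1/\mathrm{QP}$.

In every case some test succeeds, so Lemma 12 completes the proof. ∎
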